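# Characterizing linear ε-nets and linear (p,2)-theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keller and Smorodinsky gave sufficient conditions for ε-nets of size O(1/ε) and for (p,2)-theorems with O(p log p) piercing points. They asked which classes of hypergraphs admit linear bounds. We answer both questions for hereditary classes. The optimal size of (1/k)-nets equals, up to absolute constants, the VC-dimension of k-fold unions. A class has linear nets exactly when its incidence graphs have no almost regular C₄-free induced subgraphs of large degree, so linear nets pass to the dual class. A class has a linear (p,2)-theorem exactly when its dual Delaunay graphs have independent sets of linear size. As an application, points and fat triangles admit ε-nets of size O((1/ε) log*(1/ε)).

## 1. Introduction

### Notation

Hypergraphs $H=(V,E)$ are finite, may have repeated edges, and have at least one nonempty edge. The dual $H^*$ has the same incidence graph with the sides exchanged. A *trace* on $X\subseteq V$ is a set $e\cap X$ with $e\in E$. A *subhypergraph* is obtained by deleting vertices and edges, that is, by taking an induced subgraph of the incidence graph. A class is *hereditary* if it is closed under subhypergraphs.

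We write $\tau,\tau^*,\nu$ for the transversal, fractional transversal and matching numbers, ignoring empty edges. A *linear (p,2)-theorem* is a bound $\tau=O(\nu)$. We use the following parameters.

- $\operatorname{net}_H(k)$ is the least $s$ such that every nonempty $X\subseteq V$ has a subset of size at most $s$ meeting all edges with $|e\cap X|\ge |X|/k$.
- $u_H(k)$ is the VC-dimension of the family of unions of at most $k$ edges, including the empty union. We put $d=d(H)=u_H(1)$. This is the VC-dimension of $H$, or one more.
- $\rho(H)$ is the maximum of $\tau/\tau^*$ over subhypergraphs of $H$.
- For $F\subseteq E$, the graph $\operatorname{Del}(F)$ has vertex set $F$. Two members are adjacent if some vertex of $H$ lies in both and in no other member of $F$. These are the Delaunay graphs of the restrictions of $H^*$.
- $\operatorname{del}_H(m)$ is the maximum number of edges of $\operatorname{Del}(F)$ over $|F|\le m$.

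Logarithms are binary. Implicit constants in bounds for a single hypergraph are absolute.

### Previous results

The general bound is $\operatorname{net}_H(k)=O(dk\log k)$ [HW]. Linear nets were known under each of the following sufficient conditions.

- Constant shallow-cell complexity [V, CGKS].
- A linear support for the dual [PR].
- Bounded VC-dimension together with a Zarankiewicz bound for $K_{t,2}$-free induced subgraphs that is linear in both $t$ and the number of vertices (Keller and Smorodinsky [KS, Theorem 1.4]).
- Proper $q$-colourability of all subhypergraphs whose edges have size at least $h$, for fixed $q,h$ (Pálvölgyi [P], who also allows vertex costs).

In the other direction, Hoshen and Samotij [HS] proved lower bounds for uniform, almost regular, linear hypergraphs of at least logarithmic degree.

Ding, Seymour and Winkler [DSW] bounded $\tau$ polynomially in $\nu$ when no $\operatorname{Del}(F)$ is a large complete graph. Keller and Smorodinsky [KS, Theorem 1.5] proved that $\operatorname{del}_H(m)\le cm$ for all $m$ and $\nu<p$ imply $\tau=O_c(p\log p)$.

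They asked whether this logarithm can be removed, and whether linear nets pass to the dual (their Problem 4.5). They also asked which classes have linear nets or linear (p,2)-theorems (their Problems 1.1 and 1.2).

### New results

**Theorem 1.** There is an absolute constant $C_0$ such that, for every $H$ and every integer $k\ge2$,
$$u_H(k)/50\le \operatorname{net}_H(k)\le C_0\,u_H(k).$$
Moreover, for every integer $k\ge1$, each subhypergraph with $\tau^*\le k$ has $\tau\le C_0u_H(k)$.

The lower bound is the easy direction, and its idea is implicit in [PT, CMK]. The upper bound is new.

Let $K$ be the absolute constant fixed in Section 4. Define $D(H)$ as the largest $D$ such that the incidence graph has a nonempty $C_4$-free induced subgraph with all degrees in $[D,KD]$. Note that $D(H)=D(H^*)\ge1$.

**Theorem 2.** For every $H$,
$$\log D(H)=O(\rho(H))\qquad\text{and}\qquad \rho(H)=O\big(d(H)D(H)^3\big)=O\big(D(H)^5\big).$$
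For a hereditary class $\mathcal H$, the following are equivalent.

1. $\mathcal H$ admits ε-nets of size $O(1/\varepsilon)$.
2. $u_H(k)=O(k)$ uniformly over $\mathcal H$.
3. $\rho$ is bounded on $\mathcal H$.
4. $D$ is bounded on $\mathcal H$.
5. The dual class admits ε-nets of size $O(1/\varepsilon)$.

Quantitatively, $\rho(H^*)\le 2^{O(\rho(H))}$.

Thus in [KS, Theorem 1.4] the single case $K_{2,2}$ suffices, it need only be checked on almost regular subgraphs, and no VC-dimension hypothesis is needed. The weakened condition is also necessary. In particular, every degree-bounded class of bipartite graphs has linear nets (see [T] for examples).

**Theorem 3.** A hereditary class satisfies $\tau=O(\nu)$ if and only if there is a constant $g$ such that, in every member, every graph $\operatorname{Del}(F)$ has an independent set of size at least $|F|/g$.

This removes the logarithm from [KS, Theorem 1.5] and weakens its hypothesis to a necessary one. The graphs may now be dense: bounded chromatic number suffices. For sparse Delaunay graphs we have explicit bounds.

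**Theorem 4.**

(a) For every $H$ and $k\ge 1$, we have $u_H(k)\le 768\,d\,(\operatorname{del}_H(16k)+8k)$.

(b) If $c\ge1$ and $\operatorname{del}_H(m)\le cm$ for all $m$, then $\tau=O(c^2\tau^*)$ and $\tau=O(c^3\nu)$.

Low union complexity is known to give small nets for the *dual* range space [CV]. Part (a) gives them for the primal.

**Corollary 5.** Let $H$ be defined by finitely many points and Jordan regions in general position in the plane. Suppose the union of any at most $m$ regions has at most $U(m)$ crossing points on its boundary. Then $\operatorname{net}_H(k)=O(d\,(U(16k)+k))$.

In particular, for fixed $\alpha>0$, every finite planar point set has an ε-net of size $O_\alpha(\frac1\varepsilon\log^*\frac1\varepsilon)$ for triangles with all angles at least $\alpha$.

The best earlier bound we know for such triangles is $O_\alpha(\frac1\varepsilon\log\log\frac1\varepsilon)$, due to Aronov, Ezra and Sharir [AES].

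**Sharpness.** Let $J$ consist of all $r$-subsets of a $(2r-1)$-set. Then $\tau=r$, $\tau^*<2$ and $\nu=1$, while $\operatorname{del}_J(m)\le\min(2r,m^2/2)\le m\sqrt r$. So the factor $c^2$ in Theorem 4(b) is optimal. We do not know whether $c^3$ is.

The dual $J^*$ has $2r-1$ edges, so $\rho(J^*)\le1+\ln(2r-1)$ by the greedy bound [L]. Since $\rho(J)>r/2$, the exponential in Theorem 2 is necessary.

**Heredity is needed.** Adding a vertex to all edges makes $\tau=1$. It does not decrease $D$ or the size of nets for the dual.

## 2. Nets and k-fold unions

By the Sauer–Shelah lemma, a family of VC-dimension at most $u$ has at most
$$\lambda^{-u}(1+\lambda)^n\qquad(0<\lambda\le1)\tag{1}$$
traces on $n$ points. For $n\ge u\ge1$ it therefore has at most $(\mathrm en/u)^u$ traces. We treat the copies in a multiset as distinct elements. This does not change the VC-dimension.

We combine the halving method of discrepancy theory [MWW] with a greedy repair step. Put $\eta_0=1/250$.

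**Lemma 6.** Let $T$ be a multiset of $n$ vertices, let $j\ge1$ be an integer, and let $u\ge u_H(j)$. Suppose $\eta=(u/n)^{1/5}\le\eta_0$. Then there is $T'\subseteq T$ with $|T'|\le(\frac12+2\eta)n$ such that
$$|e\cap T'|\ge(\tfrac12-\eta)|e\cap T|\quad\text{for every edge with } |e\cap T|\ge 2n/j.$$

*Proof.* Identify edges with their traces on $T$. The number of unions of at most $j$ edges is at most
$$\exp\big(\eta^5n\ln(\mathrm e/\eta^5)\big)\le\exp(\eta^4n).$$
Let $Y$ be a uniformly random subset of $T$. By Hoeffding's inequality, each of the inequalities
$$|Y|\le n/2+\eta^2n,\qquad |Y\cap U|\ge |U|/2-\eta^2n\quad(U\text{ such a union})\tag{2}$$
fails with probability at most $\exp(-2\eta^4n)$. As $\eta^4n=u/\eta\ge250$, we can fix $Y$ satisfying all of them.

Start with $U=\emptyset$. While some edge with $|e|\ge2n/j$ has $|e\cap(Y\cup U)|<(\frac12-\eta)|e|$, replace $U$ by $U\cup e$.

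The new part $A=e\setminus U$ has more than $|e|/2\ge n/j$ elements, so there are fewer than $j$ steps. It also satisfies
$$|A\cap Y|<(\tfrac12-\eta)|e|-|e\cap U|\le(\tfrac12-\eta)|A|.$$
Summing over the steps, the final $U$ has $|U\cap Y|\le(\frac12-\eta)|U|$. By (2), $|U|\le\eta n$. Take $T'=Y\cup U$. ∎

When iterating the lemma we use the following estimate. If all $\eta_i\le\eta_0$ and $\eta_{i+1}\ge(4/3)^{1/5}\eta_i$, then $\sum\eta_i\le18\eta_0$, and so
$$\prod_i(1-6\eta_i)>1/2.\tag{3}$$

*Proof of Theorem 1.* Passing to a subhypergraph cannot increase $u_H$. So for the last assertion we may assume that $H$ has no empty edges and $\tau^*(H)\le k$. A rational optimal fractional transversal gives a nonempty multiset $T$ with $|e\cap T|\ge|T|/k$ for all $e$.

Put $j=4k$ and $u=u_H(4k)$. While $|T|\ge250^5u$, replace $T$ by the set $T'$ of Lemma 6. Each step multiplies $|T|$ by at most $3/4$. It multiplies each ratio $|e\cap T|/|T|$ by at least $(1-2\eta)/(1+4\eta)\ge1-6\eta$. By (3), the ratios stay above $1/(2k)=2/j$, so the lemma keeps applying to every edge. Hence $\tau\le250^5u_H(4k)$.

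Next,
$$u_H(4k)\le25u_H(k).\tag{4}$$
Indeed, put $w=u_H(k)$. The $4k$-fold unions have at most $(25\mathrm e)^{4w}<2^{25w}$ traces on any $25w$ points. This proves the last assertion with $C_0=25\cdot250^5$. The upper bound on $\operatorname{net}_H(k)$ follows, because the traces on $X$ of size at least $|X|/k$ have $\tau^*\le k$.

For the lower bound, let $X$ be shattered by $k$-fold unions, and let $N$ be a $1/(2k)$-net for $X$. Then $X\setminus N$ is a union of at most $k$ traces. They all miss $N$, so each has size less than $|X|/(2k)$. Thus $|N|\ge|X|/2$, and $u_H(k)\le2\operatorname{net}_H(2k)$. For $k\ge2$, (4) now gives
$$u_H(k)\le25u_H(\lfloor k/2\rfloor)\le50\operatorname{net}_H(k).\qquad∎$$

Since $\lceil\tau^*\rceil\le2\tau^*$, we have shown, with $C_1=2C_0$,
$$\operatorname{net}_H(k)\le\rho(H)k,\qquad u_H(k)\le2\operatorname{net}_H(2k)\le4\rho(H)k,\qquad \rho(H)\le C_1\max_k\frac{u_H(k)}k.\tag{5}$$

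For illustration, under the colouring hypothesis of [P], each colour class of a shattered set is a union of at most $k$ traces of size less than $h$. Hence $u_H(k)\le qhk$, and Theorem 1 gives nets of size $O(qh/\varepsilon)$.

## 3. Tiling a shattered set

Let $|X|=n\ge1$. Let $\mathcal T$ be a family of traces on $X$ such that every subset of $X$ is a union of at most $k$ members of $\mathcal T$. If $X$ is shattered by $k$-fold unions, the family of all traces qualifies.

Given $\sigma>0$, fix for each $Y\subseteq X$ a maximal family $M_\sigma(Y)$ of pairwise disjoint members of $\mathcal T$ that lie in $Y$ and have size at least $\sigma$. Call its members *tiles*. The uncovered part of $Y$ is a union of at most $k$ members of $\mathcal T$, all smaller than $\sigma$ by maximality. Therefore
$$M_\sigma(Y)\text{ leaves fewer than }\sigma k\text{ points of }Y\text{ uncovered.}\tag{6}$$

A *random tiling* is $M_\sigma(Y)$ with $\sigma=n/(8k)$ and $Y$ a uniformly random subset of $X$. It has at most $8k$ tiles. Let $S_x$ be the tile containing $x$, or $\emptyset$ if there is none, and let $\pi_x=\Pr[S_x\neq\emptyset]$. By (6),
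$$\sum_x\pi_x\ge 3n/8.\tag{7}$$

The next lemma applies Sauer–Shelah to a spread distribution. This combination also appears in recent work on sunflowers [S].

**Lemma 7.** For two independent random tilings and every $x\in X$, we have $\mathbb E|S_x\cap S'_x|\le12d$.

*Proof.* Let $\mu_1\ge\mu_2\ge\cdots$ be the probabilities $\Pr[y\in S_x]$, for $y\in X$. For $j\ge d$, let $Q$ consist of the first $j$ points in this order.

The set $S_x\cap Q$ takes at most $(\mathrm ej/d)^d$ values. Each value $A$ has probability at most $\Pr[A\subseteq Y]=2^{-|A|}$. So $\mathbb E\,2^{|S_x\cap Q|}\le(\mathrm ej/d)^d$, and Jensen's inequality gives
$$j\mu_j\le\mathbb E|S_x\cap Q|\le d\log(\mathrm ej/d).$$
Since $\log(\mathrm ez)/z$ decreases for $z\ge1$,
$$\mathbb E|S_x\cap S_x'|=\sum_j\mu_j^2\le d+d\int_1^\infty\frac{\log^2(\mathrm ez)}{z^2}\,dz=d+\frac{5d}{(\ln2)^2}\le12d.\qquad∎$$

*Proof of Theorem 4(a).* Let $X$ be shattered by $k$-fold unions, with $n=u_H(k)$. Take independent random tilings $M,M'$, and represent each distinct tile by one edge of $H$.

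If $s\in M$ and $s'\in M'$ are distinct and intersect, a common point lies in no other tile. So the pair is a Delaunay edge of $M\cup M'$, and different pairs give different edges. At most $8k$ pairs have $s=s'$. Thus at most $R=\operatorname{del}_H(16k)+8k$ pairs in $M\times M'$ intersect.

Put $Z=\sum|s\cap s'|$ and $W=\sum|s\cap s'|^2$, summing over $M\times M'$. Then $Z\le\sqrt{RW}$. By (7) and convexity, $\mathbb EZ=\sum_x\pi_x^2\ge n/8$. Also $W=\sum_x|S_x\cap S_x'|$, so $\mathbb EW\le12dn$. Hence $(n/8)^2\le12dnR$, that is, $n\le768dR$. ∎

*Proof of Theorem 4(b).* Let $L=\lceil137c\rceil$. We show $u_H(k)<8L(L+1)k$. By (5), this gives $\tau=O(c^2\tau^*)$.

Suppose $X$ is shattered by $k$-fold unions and $n=|X|\ge8L(L+1)k$. Give each point an independent, uniformly random pair of distinct colours from a set of $L+1$ colours. Let $Y_i$ be the set of points having colour $i$, and let $M_i=M_L(Y_i)$. We regard tiles as labelled by their colour. By (6), at most $n/8$ points are uncovered in one of their two colours.

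Call $x\in s\in M_i$ *crowded in $s$* if more than $16|s|/L$ other points of $s$ have the same colour pair as $x$. Given $Y_i$, the family $M_i$ is determined, and the second colours on $Y_i$ are independent and uniform over $L$ values. By Markov's inequality, $x$ is crowded in $s$ with conditional probability at most $1/16$. Since $\sum|Y_i|=2n$, we can fix a colouring with at most $n/8$ crowded points.

At least $3n/4$ points lie in two tiles and are crowded in neither. Regard these points as the edges of a multigraph on the tiles. Repeatedly delete any tile $s$ whose current degree is less than $|s|/4$. This removes at most $\sum_s|s|/4\le n/2$ edges, so a nonempty multigraph remains.

At a remaining tile $s$, each colour pair occurs on at most $1+16|s|/L\le17|s|/L$ edges. So $s$ has neighbours of at least $L/68>2c\ge2$ different colours. In particular, its label is the only colour common to all its points. The remaining tiles are therefore distinct traces. Their Delaunay graph has minimum degree greater than $2c$, a contradiction.

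It remains to show $\tau^*\le16c\nu$. This is the rounding argument of Chan and Har-Peled [CH]. Let $y$ be an optimal fractional matching, which has total weight $\tau^*$. Sample each nonempty edge $e$ independently with probability $y_e/2$. An intersecting pair $e,f$ becomes a Delaunay edge with probability at least $y_ey_f/8$, as one sees by fixing a common vertex. Hence $\sum y_ey_f\le4c\tau^*$, summing over unordered intersecting pairs.

Now sample with probabilities $y_e/(8c)$ instead, and delete one edge from each intersecting pair. The resulting matching has expected size at least
$$\frac{\tau^*}{8c}-\frac{4c\tau^*}{64c^2}=\frac{\tau^*}{16c}.\qquad∎$$

*Proof of Corollary 5.* General position means that boundaries meet in finitely many proper crossings, no three share a point, and no given point lies on a boundary.

Among $m$ regions, distinct Delaunay edges are witnessed by distinct faces of depth two in the arrangement. At most $2m$ faces border an uncrossed boundary curve. Every other face of depth two has a crossing point on its boundary, and that point is interior to at most two regions.

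Following Clarkson and Shor [CS], keep each region with probability $1/2$. Such a crossing point appears as a crossing on the boundary of the resulting union with probability at least $1/16$. So there are at most $16U(m)$ of them, and each borders at most four faces. Therefore $\operatorname{del}_H(m)\le64U(m)+2m$. Apply Theorems 4(a) and 1.

For triangles with angles at least $\alpha$, choose one triangle for each trace. Enlarge and perturb them slightly, to reach general position with the same traces and all angles at least $\alpha/2$. Here $d=O(1)$, and the union of $m$ such triangles has complexity $O_\alpha(m\log^*m)$ by [ABES]. ∎

## 4. Proof of Theorem 2

### The upper bound on ρ

Put $a=1/(16C_1)$ and $K=528/a$. Write $\rho=\rho(H)$.

By (5), for some $k$ there is a set $X_0$ of size at least $\rho k/C_1$ that is shattered by $k$-fold unions. The traces on $X_0$ of size at least $2\rho$ have $\tau^*\le|X_0|/(2\rho)$. So they are pierced by some $N\subseteq X_0$ with $|N|\le|X_0|/2$.

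Let $X=X_0\setminus N$ and $n=|X|$. Let $\mathcal T$ consist of the traces on $X$ of edges missing $N$. Every subset of $X$ is a union of at most $k$ members of $\mathcal T$, so Section 3 applies. Every tile of a random tiling has size between $n/(8k)\ge a\rho$ and $2\rho$.

Let $t=\lfloor(\rho/(96d))^{1/3}\rfloor$. We show that $D(H)\ge at/16$, which gives $\rho=O(dD(H)^3)$. We may assume $at/16>1$.

Take $t$ independent random tilings. Independently, form $P\subseteq X$ by keeping each point with probability $t/\rho$. Consider the incidence graph between $P$ and all the tiles, each labelled by its tiling. Delete every point that lies on a 4-cycle and every tile of degree greater than $33t$.

Condition on $x\in P$. By Lemma 7, the probability that $x$ is deleted is at most
$$\binom t2\cdot12d\cdot\frac t\rho\le\frac1{16}.$$
The tile containing $x$ in a given tiling contains at most $2t$ other points of $P$ in expectation. So the probability that this tile exists and is deleted is at most $1/16$. By (7), the expected number of surviving edges is at least
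$$\frac{t^2}\rho\sum_x\Big(\pi_x-\frac18\Big)\ge\frac{t^2n}{4\rho}.$$
The expected number of nodes is at most $tn/\rho+tn/(a\rho)\le2tn/(a\rho)$. So in some outcome the number of edges exceeds $at/16$ times the number of nodes.

Repeatedly deleting nodes of degree at most $at/16$ leaves a nonempty $C_4$-free graph. Its degrees lie between $at/16$ and $33t=K\cdot at/16$. The degrees are at least two and there is no 4-cycle, so different tile nodes have different neighbourhoods and come from different edges of $H$. The graph is thus an induced subgraph of the incidence graph, as required.

Finally, suppose $d\ge7$. By Bertrand's postulate there is a prime $q=\Omega(\sqrt d)$ with $q^2+q+1\le d$. On a shattered set, the lines of a projective plane of order $q$ occur as traces. Hence $D(H)\ge q+1$. So in all cases $d=O(D(H)^2)$.

### The lower bound on ρ

This direction is related to [HS]. We need a version with no assumption relating the degree to the number of vertices, and we prove it by entropy.

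Let $D=D(H)$ be witnessed by vertices $P$ and edges $S$, and view the members of $S$ as subsets of $P$. Write $N=|S|$. The degree bounds and $C_4$-freeness give
$$|P|\le KN,\qquad N\ge D(D-1).\tag{8}$$
As $\rho\ge1$, we may assume $D$ is large. Put
$$t=\lfloor\log D\rfloor\ge16,\qquad q=\frac1{2KD}\le2^{-t},\qquad m=qN\ge1.$$

Form $X\subseteq P$ by keeping each point with probability $2t/D$. By Chebyshev's inequality, each $s\in S$ has $|s\cap X|<t$ with probability at most $2/t\le1/8$. By two applications of Markov's inequality, we can fix $X$ such that at least half of the members of $S$ have $|s\cap X|\ge t$, and
$$|X|\le4tKN/D=8K^2tm.$$

Now form $R\subseteq S$ by keeping each member independently with probability $q$. Let $\xi_s$ indicate that $s\in R$, and let $U=X\cap\bigcup R$. We estimate the entropy of $U$ in two ways.

Suppose $|s\cap X|\ge t$. Each point of $s$ is covered by $R\setminus\{s\}$ with probability at most $KDq=1/2$. These events are independent by $C_4$-freeness. Thus
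$$\Pr[s\cap X\subseteq U]\le q+2^{-t}\le2^{1-t}.$$
This event is certain when $\xi_s=1$. Hence the mutual information satisfies
$$I(U;\xi_s)\ge q\,\mathrm{KL}\big(\operatorname{law}(U\mid\xi_s=1)\,\|\,\operatorname{law}(U)\big)\ge q(t-1).$$
As the $\xi_s$ are independent,
$$\operatorname{Ent}(U)\ge\sum_sI(U;\xi_s)\ge m(t-1)/2.$$

In the other direction, unary coding gives $\operatorname{Ent}(|R|)\le m+1\le2m$. Let $\lambda=1/(64K^2)$. Given $|R|=j$, the set $U$ takes at most $\lambda^{-4\rho j}(1+\lambda)^{|X|}$ values, by (1) and (5). Therefore
$$\operatorname{Ent}(U)\le2m+4\rho m\log(64K^2)+tm/4.$$
Comparing the two estimates gives $t\le10+16\rho\log(64K^2)$. So $\log D=O(\rho)$.

### The equivalences

Conditions 1, 2 and 3 are equivalent by (5) and heredity. Conditions 3 and 4 are equivalent by the two bounds just proved. Condition 4 is invariant under duality, so it is also equivalent to condition 5. Finally, $\rho(H^*)=O(D(H)^5)\le2^{O(\rho(H))}$. ∎

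## 5. Proof of Theorem 3

**Necessity.** Suppose $\tau\le C\nu$ throughout the class. Let $\operatorname{Del}(F)$ have $m$ non-isolated vertices. Keep only these $m$ edges of $H$, and one witness vertex for each Delaunay edge.

Every vertex of this subhypergraph has degree two, so $\tau\ge m/2$ and $\nu\ge m/(2C)$. Its matchings are independent sets of $\operatorname{Del}(F)$. Adding the isolated vertices gives an independent set of size at least $|F|/(2C)$.

**Sufficiency.** Assume from now on that every $\operatorname{Del}(F)$ in $H$ has an independent set of size at least $|F|/g$. The *depth* of a family of edges is the largest number of its members that share a vertex.

We first bound $D(H)$. We then find about $\tau^*$ edges of bounded depth, and finally reduce their depth to one.

**Lemma 8.** $D(H)$ is bounded in terms of $g$.

*Proof.* Take $D,P,S,N$ as in (8). Asymptotic notation refers to $D\to\infty$ with $g$ fixed, uniformly in $N$. Let $\Gamma$ be the graph on $S$ in which two members are adjacent if they share a point of $P$.

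Let $A\subseteq S$ with $|A|\ge ND^{-1/4}$, and let $a_x$ count the members of $A$ containing $x\in P$. Then $\sum a_x\ge D|A|$, and the average of the $a_x$ is at least $D^{3/4}/K$. By $C_4$-freeness and convexity, for large $D$ the degree sum of $\Gamma[A]$ is
$$\sum_xa_x(a_x-1)\ge D|A|\,(D^{3/4}/K-1)\ge|A|\,D^{7/4}/(2K).\tag{9}$$

We use the Kleitman–Winston procedure [KW]. Given an independent set $I$ of $\Gamma$, start with $A=S$ and $T=\emptyset$. While $|A|\ge ND^{-1/4}$, take a vertex $s$ of maximum degree in $\Gamma[A]$, breaking ties by a fixed order. If $s\in I$, add it to $T$ and delete it and its neighbours from $A$. Otherwise delete only $s$.

At the end, $I\subseteq T\cup A$ and $|A|<ND^{-1/4}$, and $A=A(T)$ is determined by $T$. By (9), $|T|\le\ell:=2KND^{-7/4}$.

Form $R\subseteq S$ by keeping each member with probability $q=D^{-8/5}$. By (8), $qN\to\infty$. There are at most $(\mathrm eN/\ell)^\ell=\exp(o(qN))$ sets $T$. For each of them, $|R\cap A(T)|$ has mean $o(qN)$, so Chernoff's bound gives
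$$\Pr\big[|R\cap A(T)|\ge qN/(8g)\big]\le2^{-qN/(8g)}.$$
Since $\ell=o(qN)$, with probability $1-o(1)$ every independent set of $\Gamma[R]$ has size less than $qN/(4g)$.

The expected number of triples in $R$ sharing a point of $P$ is $O(ND^3q^3)=o(qN)$. Delete one member from each such triple. With probability $1-o(1)$, this leaves a family $F$ with $|F|\ge qN/2$.

Every point of $P$ lies in at most two members of $F$, so $\Gamma[F]$ is a subgraph of $\operatorname{Del}(F)$. For large $D$, this contradicts the hypothesis. ∎

**Lemma 9.** $H$ has a family of at least $\tau^*/2$ nonempty edges with depth at most $24\cdot250^5\rho(H^*)$.

*Proof.* Write $\rho^*=\rho(H^*)$. A rational optimal fractional matching gives a multiset $T$ of $n$ nonempty edges of depth at most $\Delta$, where $n/\Delta=\tau^*\ge1$. We modify $T$ and the real number $\Delta$, maintaining the depth bound and the inequality $n/\Delta\ge\tau^*/2$.

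While $\Delta\ge24\cdot250^5\rho^*$, apply Lemma 6 to $H^*$ with
$$j=\lceil4n/\Delta\rceil\le6n/\Delta,\qquad u=24\rho^*n/\Delta.$$
This is allowed, since $u\ge u_{H^*}(j)$ by (5), and $\eta=(24\rho^*/\Delta)^{1/5}\le\eta_0$. Replace $T$ by $T\setminus T'$ and $\Delta$ by $(\frac12+\eta)\Delta$.

A vertex lying in at least $\Delta/2\ge2n/j$ members of $T$ loses at least a $(\frac12-\eta)$ fraction of them. So the depth bound is preserved. The ratio $n/\Delta$ is multiplied by at least $(1-4\eta)/(1+2\eta)\ge1-6\eta$. Since $\Delta$ is multiplied by at most $3/4$ in each step, (3) shows that $n/\Delta\ge\tau^*/2$ throughout.

At the end, every edge has multiplicity at most $\Delta$ in $T$. Keeping one copy of each leaves at least $n/\Delta\ge\tau^*/2$ edges. ∎

**Lemma 10.** For every integer $b\ge2$ there is $\alpha=\alpha(b,g)>0$ such that every family $R$ of $n$ edges with depth at most $b$ has a subfamily of at least $\alpha n$ edges with depth at most $b-1$.

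*Proof.* For $b=2$, take a largest independent set of $\operatorname{Del}(R)$. Let $b\ge3$. We may assume $n$ is large in terms of $b$ and $g$, since otherwise a single edge suffices.

Put $\delta=1/(128gb^2)$, and choose $\gamma\in(0,1)$ with $\gamma\ln(\mathrm e/\gamma)\le2^{-b-1}\delta$. Set
$$\theta=\gamma\delta,\qquad \beta=\binom b2\theta^2(1-\theta)^{b-2},\qquad L=\Big\lfloor\frac1{4b\beta}\Big\rfloor.$$
As $4b\beta\le1$, we have $1/(8b)\le L\beta\le1/(4b)$.

A *block* is a set of $b$ members of $R$ with a common vertex. That vertex lies in no other member of $R$. We want a large subfamily containing no block. Suppose for a contradiction that every subfamily of size at least $n/(4gbL)$ contains a block.

Call $T\subseteq R$ *rich* if $|T|\le\gamma n$ and there are at least $\delta n$ blocks $B$ with $|B\cap T|=2$ whose remainders $B\setminus T$ are pairwise disjoint.

*Step 1: some $I\subseteq R$ with $|I|\ge n/(2g)$ contains no rich set.*

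Let $Z$ be a uniformly random subset of $R$. For a fixed rich $T$, the probability that $Z$ meets all of the disjoint remainders is at most $\exp(-2^{-b}\delta n)$. There are at most $(\mathrm e/\gamma)^{\gamma n}\le\exp(2^{-b-1}\delta n)$ rich sets. So we can fix $Z$ with $|Z|\ge n/2$ such that every rich $T$ has a block $B$ with $|B\cap T|=2$ and $(B\setminus T)\cap Z=\emptyset$.

If also $T\subseteq Z$, then $B\cap Z=B\cap T$ is an edge of $\operatorname{Del}(Z)$ inside $T$. So a largest independent set $I$ of $\operatorname{Del}(Z)$ contains no rich set, and $|I|\ge n/(2g)$.

*Step 2: $I$ contains a rich set.*

Take a maximal collection $\mathcal L$ of blocks inside $I$ such that any two share at most one element and each element lies in at most $L$ of them.

Suppose at least half the elements of $I$ lie in fewer than $L$ blocks of $\mathcal L$. Among these we can greedily choose at least $|I|/(2bL)\ge n/(4gbL)$ elements, no two in a common block of $\mathcal L$. They contain a block, and it can be added to $\mathcal L$, contrary to maximality. Hence $|\mathcal L|\ge L|I|/(2b)$.

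Form $T\subseteq I$ by keeping each element with probability $\theta$. Call $B\in\mathcal L$ *active* if $|B\cap T|=2$, which happens with probability $\beta$. Call $B$ *isolated* if it is active and no other active block meets $B\setminus T$.

Condition on a value of $B\cap T$ that makes $B$ active. At most $bL$ other blocks of $\mathcal L$ meet $B\setminus T$. Each shares just one element with $B$, so it is active with conditional probability
$$\binom{b-1}2\theta^2(1-\theta)^{b-3}\le2\beta.$$
Thus $B$ is isolated with conditional probability at least $1-2bL\beta\ge1/2$. The number $W$ of isolated blocks satisfies
$$\mathbb EW\ge\frac{\beta|\mathcal L|}2\ge\frac{|I|}{32b^2}\ge2\delta n.$$

The remainders of isolated blocks are nonempty and pairwise disjoint, so $W\le n$. Also $\Pr[|T|>\gamma n]\le\theta/\gamma=\delta$. Hence some outcome has $|T|\le\gamma n$ and $W\ge\delta n$. This $T$ is rich, contradicting Step 1. ∎

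We can now finish the proof. By Lemma 8 and Theorem 2, both $\rho(H)$ and $\rho(H^*)$ are at most some $r=r(g)$. Lemma 9 gives at least $\tau^*/2$ nonempty edges of depth at most some integer $b_0=b_0(g)$. Applying Lemma 10 for $b=b_0,\dots,2$ leaves a matching. Therefore
$$\nu\ \ge\ \frac{\tau^*}2\prod_{b=2}^{b_0}\alpha(b,g)\ \ge\ \frac{\tau}{2r}\prod_{b=2}^{b_0}\alpha(b,g).\qquad∎$$

## References

[ABES] B. Aronov, M. de Berg, E. Ezra, M. Sharir, Improved bounds for the union of locally fat objects in the plane, *SIAM J. Comput.* 43 (2014).

[AES] B. Aronov, E. Ezra, M. Sharir, Small-size ε-nets for axis-parallel rectangles and boxes, *SIAM J. Comput.* 39 (2010).

[CGKS] T. M. Chan, E. Grant, J. Könemann, M. Sharpe, Weighted capacitated, priority, and geometric set cover via improved quasi-uniform sampling, *SODA* 2012.

[CH] T. M. Chan, S. Har-Peled, Approximation algorithms for maximum independent set of pseudo-disks, *Discrete Comput. Geom.* 48 (2012).

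[CMK] M. Csikós, N. H. Mustafa, A. Kupavskii, Tight lower bounds on the VC-dimension of geometric set systems, *J. Mach. Learn. Res.* 20 (2019).

[CS] K. L. Clarkson, P. W. Shor, Applications of random sampling in computational geometry, II, *Discrete Comput. Geom.* 4 (1989).

[CV] K. L. Clarkson, K. Varadarajan, Improved approximation algorithms for geometric set cover, *Discrete Comput. Geom.* 37 (2007).

[DSW] G. Ding, P. Seymour, P. Winkler, Bounding the vertex cover number of a hypergraph, *Combinatorica* 14 (1994).

[HS] I. Hoshen, W. Samotij, Optimal lower bounds for epsilon-nets for lines in the plane, arXiv:2608.11457.

[HW] D. Haussler, E. Welzl, ε-nets and simplex range queries, *Discrete Comput. Geom.* 2 (1987); see also J. Komlós, J. Pach, G. Woeginger, Almost tight bounds for ε-nets, ibid. 7 (1992).

[KS] C. Keller, S. Smorodinsky, New sufficient conditions for linear-sized epsilon-nets and (p,2)-theorems, arXiv:2507.07269.

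[KW] D. J. Kleitman, K. J. Winston, On the number of graphs without 4-cycles, *Discrete Math.* 41 (1982).

[L] L. Lovász, On the ratio of optimal integral and fractional covers, *Discrete Math.* 13 (1975).

[MWW] J. Matoušek, E. Welzl, L. Wernisch, Discrepancy and approximations for bounded VC-dimension, *Combinatorica* 13 (1993).

[P] D. Pálvölgyi, Note on polychromatic coloring of hereditary hypergraph families III, arXiv:2611.28664.

[PR] E. Pyrga, S. Ray, New existence proofs for ε-nets, *SoCG* 2008.

[PT] J. Pach, G. Tardos, Tight lower bounds for the size of epsilon-nets, *J. Amer. Math. Soc.* 26 (2013).

[S] Bounded VC-dimension implies the Erdős–Rado sunflower conjecture, arXiv:2609.18995.

[T] I. Tomon, Independent sets in degree-bounded graphs, arXiv:2611.41156.

[V] K. Varadarajan, Weighted geometric set cover via quasi-uniform sampling, *STOC* 2010.
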